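\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\To}{\rightarrow}
\newcommand{\pd}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cang}{\widetilde{\angle}}
\newcommand{\cigar}{\mathcal{C}}

\title[Ancient solutions and steady breathers in dimension three]{Bounded curvature of ancient Ricci flows and rigidity of steady breathers in dimension three}
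\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 53C20, 53C23, 53C25}

\begin{document}

\begin{abstract}
We prove that every complete three-dimensional ancient solution of the Ricci flow has bounded curvature. No non-collapsing condition and no growth condition is assumed. We then show that every complete three-dimensional steady breather, and in particular every steady Ricci soliton, is a gradient steady Ricci soliton. It is therefore flat, a quotient of the 3D cigar soliton, the Bryant soliton, or a flying wing.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{steady Ricci soliton} is a complete Riemannian manifold $(M^n,g)$ with a complete vector field $X$ such that
\begin{equation}\label{eqn:soliton}
\Ric = \tfrac12 \mathscr{L}_X g .
\end{equation}
It is \emph{gradient} if $\Ric=\nabla^2 f$ for some function $f$. Pulling back $g$ by the flow of $-X$ gives a Ricci flow that exists for all time. Thus steady solitons belong to two larger classes. An \emph{ancient solution} is a Ricci flow $g(t)$ defined for $t\in(-\infty,0]$. A \emph{steady breather} is a Ricci flow on an interval $[0,T]$, $T>0$, such that $g(T)=\varphi^*g(0)$ for a diffeomorphism $\varphi$. All flows below are smooth and connected, and a flow is called complete if each metric $g(t)$ is complete.

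Much is known about gradient steady solitons in dimension three. The classical examples are the Bryant soliton and the 3D cigar soliton $\Real\times\cigar$, where $\cigar$ is Hamilton's cigar \cite{Hsurface}. S. Brendle \cite{Br1} proved that the Bryant soliton is the only nonflat non-collapsed one. R. Hamilton conjectured that there are further collapsed examples, now called flying wings, and H.-D. Cao and C. He \cite{CH} studied deformations of $\Real\times\cigar$ with this conjecture in mind. Y. Lai constructed the flying wings \cite{L1,L3}. She also proved in \cite{L2} that every positively curved gradient steady soliton in dimension three is the Bryant soliton or a flying wing, is $O(2)$-symmetric, and has a point of maximal scalar curvature. For higher dimensions see \cite{CLL,Fang}. The three-dimensional non-collapsed ancient solutions were classified in \cite{Br2,BDS}, and collapsed examples can be found in \cite{BKN,BBLL}.

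This theory rests on a curvature bound, which is needed for Hamilton's Harnack inequality and for the usual compactness and uniqueness arguments. B.-L. Chen \cite{Chen} showed that a complete three-dimensional ancient solution has non-negative sectional curvature. On a gradient steady soliton the curvature is then bounded, because $R+\abs{\nabla f}^2$ is constant. For non-collapsed ancient solutions a bound follows from the arguments of G. Perelman \cite[\S 11]{P}; see \cite{CL} for higher dimensional results of this kind. Neither argument applies to a collapsed ancient solution, or even to a non-gradient steady soliton. The difficulty is real: E. Cabezas-Rivas and B. Wilking \cite{CW} constructed a complete three-dimensional Ricci flow on $[0,\infty)$ with non-negative curvature whose curvature is unbounded at every time. Our main result says that ancient solutions cannot behave in this way.

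\begin{thm}\label{thm:main}
Let $(M^3,g(t))$, $t\in(-\infty,0]$, be a complete ancient solution of the Ricci flow. Then
\[
\sup_{M\times(-\infty,0]}\abs{\Rm}<\infty .
\]
\end{thm}

In particular, Hamilton's Harnack inequality holds on every complete three-dimensional ancient solution. Our second result extends Perelman's theorem that compact steady breathers are trivial \cite[\S 2]{P} to all complete flows in dimension three.

\begin{thm}\label{thm:breather}
Every complete three-dimensional steady breather is the flow of a gradient steady Ricci soliton. In particular, if $(M^3,g,X)$ is a steady Ricci soliton, then $X$ is the sum of a gradient vector field and a Killing vector field.
\end{thm}

Combining this with \cite{L2}, we remove the gradient hypothesis from the structure theory of steady solitons.

\begin{cor}
A three-dimensional steady Ricci soliton, or complete steady breather, is flat, a quotient of $\Real\times\cigar$, the Bryant soliton, or an $O(2)$-symmetric flying wing, up to scaling.
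\end{cor}

\begin{remark}
For shrinking breathers the analogue of Theorem \ref{thm:breather} is due to L. Cheng and Y. Zhang \cite{ChZ}. The expanding analogue is false, since P. Topping and H. Yin \cite{TY} found non-gradient expanding solitons on surfaces. Completeness of $X$ is part of our definition of a soliton. We do not address the uniqueness of flying wings, and our proofs are special to dimension three.
\end{remark}

The main step in the proof of Theorem \ref{thm:main} is to follow a point backward in time, starting from a region that collapses to a plane along circles of length $\lambda$. At scale $s$ such a region has volume about $\lambda s^2$. An edge of the collapsed region carries total scalar curvature at least $cs$, and scalar curvature destroys volume. Hence an edge cannot stay nearby for longer than $C\lambda s$, which is much shorter than the parabolic time $s^2$. The resulting errors are summable over all dyadic scales, see Proposition \ref{prop:iteration}. It follows that the circles have comparable lengths all along a distant cross-section of $M$. On the other hand, an estimate for the Urysohn width shows that no cross-section is thin everywhere.

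The idea of comparing the length of the circle with the backward speed of an edge is taken from \cite[\S 3]{L2}, as is the use of Perelman's curvature estimate on local covers. There the flow is a gradient soliton, so that bounded curvature and the Harnack inequality are available. Here the volume argument replaces them. The last step in the proof of Theorem \ref{thm:breather}, which compares the sizes of two limit cigars, is modeled on Lai's proof that $R$ attains its maximum.

Section 2 recalls the results that we use. In Section 3 we study collapsed regions backward in time. Theorem \ref{thm:main} is proved in Section 4 and Theorem \ref{thm:breather} in Section 5.

\section{Preliminaries}

In this section $(M^3,g(t))$ is a complete ancient solution. We write $d_t$ and $B_t(x,\rho)$ for the distance and the balls of $g(t)$, and we drop $t$ when the time is clear. In Sections 2 and 3 the letters $c$ and $C$ denote positive universal constants, unless a dependence is indicated.

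\begin{thm}[{\cite[Corollary 2.4 and Theorem 1.1]{Chen}}]\label{thm:Chen}
Each $g(t)$ has non-negative sectional curvature. If $g(t_0)$ has bounded curvature and $t_0<0$, then the curvature is bounded on $M\times[t_0,t_0+\delta]$ for some $\delta>0$.
\end{thm}

The second statement holds because, by Chen's uniqueness theorem, the flow agrees for a short time with Shi's solution \cite{Shi}. By the first, $g(t)$ is non-increasing in $t$, $\abs{\Rm}\leq CR$, and the comparison theorems of Bishop--Gromov and Toponogov apply to each $g(t)$.

\begin{thm}[{\cite[Corollary 11.6(b)]{P}, \cite[Corollary 45.1(b)]{KL}}]\label{thm:Perelman}
For each $w>0$ there are $\Lambda,\tau>0$ with the following property. Let $g(t)$, $t\in[-\tau\rho^2,0]$, be a three-dimensional Ricci flow with non-negative sectional curvature, not necessarily complete. If $B_0(x,\rho)$ is relatively compact and has volume at least $w\rho^3$, then $R\leq\Lambda\rho^{-2}$ on $B_t(x,\rho/4)$ for all $t\in[-\tau\rho^2/2,0]$.
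\end{thm}

Define the \emph{curvature scale}
\[
r(x,t)=\sup\set{\rho>0: R(\cdot,t)\leq\rho^{-2}\text{ on }B_t(x,\rho)} .
\]
It is $1$-Lipschitz in $x$, unless $g(t)$ is flat. If $r(x,t_0)\geq\rho$, then the exponential map of $g(t_0)$ at $x$ is a local diffeomorphism on the ball of radius $\rho$ in $T_xM$. This ball, with the pulled back flow, is called the \emph{local cover} at $x$.

\begin{lemma}\label{lem:scale}
\begin{enumerate}
\item If $\vol B_t(x,\rho)\geq w\rho^3$, then $r(x,t)\geq c(w)\rho$.
\item There are constants $c_0\in(0,1)$ and $C_m$ such that $r(x,t_0)\geq\rho$ implies
\[
\abs{\nabla^m\Rm}(x,t_0)\leq C_m\rho^{-m-2},\qquad r(x,t)\geq c_0\rho\quad\text{for } t\in[t_0-c_0\rho^2,t_0].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is contained in Theorem \ref{thm:Perelman}. For (2), the ball of radius $\rho/2$ in the local cover has volume at least $c\rho^3$ at time $t_0$. So Theorem \ref{thm:Perelman} gives $R\leq C\rho^{-2}$ on its $g(t)$-ball of radius $\rho/8$, for $t\in[t_0-c\rho^2,t_0]$. This ball projects onto $B_t(x,\rho/8)$, because a curve is no longer at time $t_0$ than at time $t$. The derivative bounds follow from Shi's local estimates.
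\end{proof}

We use the distance estimates of \cite[Lemma 8.3]{P}, which need no global curvature bound:
\begin{align}
(\pd_t-\Delta)\,d_t(x,\cdot)&\geq -C/\rho\quad\text{outside }B_t(x,\rho),\text{ if } r(x,t)\geq\rho, \label{eqn:heatd}\\
0\geq \frac{d}{dt}\,d_t(x,y)&\geq -C\left(r(x,t)^{-1}+r(y,t)^{-1}\right). \label{eqn:distortion}
\end{align}
They hold in the sense of barriers, and in the sense of distributions.

Let $\lambda(x,t)$ be twice the injectivity radius of $g(t)$ at $x$. If $\lambda(x,t)<r(x,t)$, it is the length of a shortest geodesic loop at $x$. By \cite[Theorem 4.3]{CGT} and the Bishop--Gromov inequality,
\begin{equation}\label{eqn:CGT}
\vol B_t(x,\rho)\leq C\lambda(x,t)\rho^2\quad\text{if } r(x,t)\geq\rho .
\end{equation}

\begin{lemma}\label{lem:loop}
Suppose $r(x,t)\geq\rho$ for $t\in[t_1,t_2]$, and put $\theta=(t_2-t_1)\rho^{-2}$. If $\lambda(x,t_1)<\rho$ or $e^{\theta}\lambda(x,t_2)<\rho$, then
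\[
\lambda(x,t_2)\leq\lambda(x,t_1)\leq e^{\theta}\lambda(x,t_2).
\]
\end{lemma}

\begin{proof}
A geodesic loop at $x$ of length $\ell<\rho$ has no conjugate points. By the implicit function theorem it continues uniquely in time, in both directions, as long as $\ell<\rho$. It never becomes the constant loop, which is isolated. The first variation formula gives $\ell'=-\int\Ric(\dot\gamma,\dot\gamma)\in[-\rho^{-2}\ell,0]$, and the lemma follows.
\end{proof}

Next we consider sequences $(M_i,g_i,x_i)$ of pointed time slices of complete ancient solutions. A \emph{limit} means a pointed Gromov--Hausdorff limit of a subsequence. It is an Alexandrov space of non-negative curvature, and it splits off a factor $\Real$ if it contains a line; see \cite{BGP,BBI}. The limit has dimension three exactly when $\vol B(x_i,1)$ stays away from zero. In that case the convergence is smooth, by Lemma \ref{lem:scale} and \eqref{eqn:CGT}. Comparison angles are denoted by $\cang$.

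\begin{definition}
A \emph{$K$-tripod at $x$ at scale $s$} consists of three points $q^+,q^-,z$ at distance at least $Ks$ from $x$ such that
\[
\cang q^+xq^->\pi-K^{-1},\qquad \cang q^\pm xz>\frac{\pi}{2}-K^{-1}.
\]
\end{definition}

Tripods are stable in the following sense. Suppose that $q^\pm$ and $z$ are at distance at least $L$ from $x$, and that the mutual distances of the four points are changed by at most $\delta\leq L/2$. By the law of cosines, the cosines of the comparison angles at $x$ change by at most $C\delta/L$.

\begin{lemma}\label{lem:tripod}
Suppose that $x_i$ has a $K_i$-tripod $q_i^\pm,z_i$ at scale $1$, with $K_i\To\infty$. Let $d(x_i,y_i)$ be bounded and let $s_i\leq1$. Then every limit of $(M_i,s_i^{-2}g_i,y_i)$ is a product $\Real\times N$ with $N$ non-compact, and $s_i^{-1}\left(d(q_i^+,\cdot)-d(q_i^+,y_i)\right)$ converges to the coordinate on $\Real$.
\end{lemma}

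\begin{proof}
By stability we may assume $y_i=x_i$. By Toponogov's theorem, the segments from $y_i$ to $q_i^\pm$ converge to the two halves of a line, and the segments to $z_i$ converge to a ray orthogonal to this line. The limit of the distance functions is $1$-Lipschitz and has unit slope along the line, so it is the coordinate on $\Real$.
\end{proof}

Finally, the \emph{Urysohn $2$-width} of a compact metric space $Y$ is the infimum of all $\rho$ such that $Y$ has a continuous map to a two-dimensional simplicial complex with fibers of diameter at most $\rho$. By Lebesgue's covering theorem it is positive if $Y$ contains a topological $3$-cube. The next result extends a theorem of L. Guth \cite{Guth} to metric spaces.

\begin{thm}[\cite{LLNR,Pa}]\label{thm:width}
There is $\eps_*>0$ such that the following holds. If every ball of radius $\rho$ in a compact metric space $Y$ has three-dimensional Hausdorff content at most $\eps_*\rho^3$, then the Urysohn $2$-width of $Y$ is at most $\rho$.
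\end{thm}

\section{Collapsed regions backward in time}

In this section all flows are complete ancient solutions on \emph{oriented} three-manifolds. We first describe regions that collapse to a plane. Then we show that edges carry curvature, and use this to double the size of a planar region by going back a short time.

\begin{lemma}\label{lem:plane}
Suppose that the time slices $(M_i,g_i,x_i)$ converge to $(Y,x)$.
\begin{enumerate}
\item If a neighborhood of $x$ is isometric to an open subset of $\Real^2$, then $\liminf r(x_i)>0$.
\item If $Y=\Real^2$, then $r(x_i)\To\infty$, and $\lambda(y_i)/\lambda(x_i)\To1$ whenever $d(x_i,y_i)$ is bounded. Moreover $\vol B(x_i,1)\geq c\lambda(x_i)$ for large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with the following
\begin{claim}
If $Y$ splits off a factor $\Real^2$ and $\liminf r(x_i)>0$, then $R(x_i)\To0$.
\end{claim}
By Lemma \ref{lem:scale}, the local covers of a fixed radius subconverge smoothly. Every linear function $u$ of unit slope on the factor $\Real^2$ is, up to a constant, a limit of functions $d(a_i,\cdot)-d(a_i,x_i)$ with $d(a_i,x_i)\To\infty$. By Hessian comparison, their lifts converge to a concave function $\tilde u$. Applying this to $-u$ shows that $\tilde u$ is affine. It is $1$-Lipschitz and has unit slope along the limit of the lifted segments to $a_i$, so $\abs{\nabla\tilde u}=1$. Thus the limit of the local covers has two orthonormal parallel vector fields. In dimension three it must be flat, which proves the claim.

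(1) Suppose $r(x_i)\To0$ along a subsequence. Minimize the ratio of $r$ to the distance from $\pd B(x_i,\delta_i)$, where $\delta_i=r(x_i)^{1/2}$. This gives points $y_i\To x$ with $r_i=r(y_i)\To0$ and $r\geq r_i/2$ on $B(y_i,2r_i)$. There is a point $y_i'$ with $d(y_i,y_i')\leq r_i$ and $R(y_i')=r_i^{-2}$. Choose four points of $M_i$ that converge to the ends of two short orthogonal segments with midpoint $x$. Their comparison angles at $y_i'$ tend to $\pi$ and $\pi/2$. Hence every limit of $(M_i,r_i^{-2}g_i,y_i')$ splits off $\Real^2$, and this contradicts the claim.

(2) By (1) and the claim, $R\To0$ uniformly on bounded sets. So $r(x_i)\To\infty$, and the local covers converge smoothly to $\Real^3$ in normal coordinates. Also $\lambda_i=\lambda(x_i)\To0$, since the limit is two-dimensional. Let $u_i^1,u_i^2$ be normalized distance functions that converge to the coordinates on $Y$. As in the claim, we may assume that their lifts converge to the coordinates $\xi^1,\xi^2$ of $\Real^3$.

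A shortest loop at $x_i$ defines a local deck transformation $\gamma_i$ with $\abs{\gamma_i(0)}=\lambda_i$. It is an isometry, defined on larger and larger balls, and it preserves the orientation and the lifts of $u_i^1,u_i^2$. Hence $\gamma_i\To\mathrm{id}$. Put $w_i=\gamma_i-\mathrm{id}$ and $\mu_i=\abs{w_i(0)}+\abs{Dw_i(0)}$. The transformation law of the Christoffel symbols gives
\[
\abs{D^2w_i}\leq o(1)\left(\abs{w_i}+\abs{Dw_i}\right)
\]
on bounded sets. So $w_i/\mu_i$ subconverges in $C^1_{loc}$ to a nonzero Killing field $W$ of $\Real^3$. For $\tau>0$, the iterates $\gamma_i^{\lfloor\tau/\mu_i\rfloor}$ converge to the time $\tau$ flow of $W$. This flow therefore preserves $\xi^1$ and $\xi^2$, and so $W$ is a constant vector field. It follows that $\gamma_i$ moves each point of a bounded set by $(1+o(1))\lambda_i$. Thus $\lambda(y_i)\leq(1+o(1))\lambda(x_i)$. The opposite inequality follows by exchanging $x_i$ and $y_i$.

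The map $u_i=(u_i^1,u_i^2)$ is $2$-Lipschitz, and its lift converges to the identity on the plane $\set{\xi^3=0}$. By degree theory, $u_i(B(x_i,1/2))$ contains a disc of radius $1/4$. Taking preimages of a $2\lambda_i$-separated set, we find $c\lambda_i^{-2}$ points of $B(x_i,1/2)$ at mutual distance at least $\lambda_i$. The injectivity radius at these points is larger than $\lambda_i/4$. So the balls of radius $\lambda_i/4$ around them are disjoint, and each has volume at least $c\lambda_i^3$.
\end{proof}

Fix a metric that induces the pointed Gromov--Hausdorff topology. We say that $x$ is \emph{$\eps$-planar at scale $s$} at time $t$ if $(M,s^{-2}g(t),x)$ is $\eps$-close to $(\Real^2,0)$. Lemma \ref{lem:plane} and \eqref{eqn:CGT} give

\begin{cor}\label{cor:planar}
For each $\eta\in(0,1]$ there is $\eps(\eta)>0$ such that, if $x$ is $\eps(\eta)$-planar at scale $s$, then
\[
r(x)\geq s,\qquad c\lambda(x)s^2\leq\vol B(x,s)\leq C\lambda(x)s^2,
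\]
and $(1+\eta)^{-1}\lambda(x)\leq\lambda(y)\leq(1+\eta)\lambda(x)$ for all $y\in B(x,s)$.
\end{cor}

The next lemma expresses the fact that an edge carries a definite amount of scalar curvature per unit length, however thin the manifold is. For the topology of such edges see \cite{SY}.

\begin{lemma}\label{lem:edge}
For each $\eps>0$ there is $K_0=K_0(\eps)\geq 1$ with the following property. Suppose that, at some time, $x$ has a $K_0$-tripod at scale $s$ and
\[
\vol B(x,s)\leq \frac{s^3}{K_0},\qquad \int_{B(x,K_0s)}R\leq\frac{s}{K_0}.
\]
Then $x$ is $\eps$-planar at scale $2s$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $(M_i,g_i,x_i)$ with $s=1$ and $K_0=i$. By Lemma \ref{lem:tripod} they subconverge to $\Real\times N$, where $N$ is non-compact and one-dimensional. Since $N$ is not a line, the limit is the half-plane $\Real\times[0,\infty)$. The functions $u_i=d(q_i^+,\cdot)-d(q_i^+,x_i)$ converge to the first coordinate. Choose $e_i\in M_i$ converging to $(0,0)$. We shall bound $\int_{B(e_i,1)}R$ from below, which is a contradiction.

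For $y\in M_i$, let $\sigma(y)$ be the supremum of all $\rho$ for which there are points $a_1,b_1,a_2,b_2$ at distance $\rho$ from $y$ such that $\cang a_jyb_j>\pi-\frac1{10}$ and the other four comparison angles at $y$ exceed $\frac\pi2-\frac1{10}$. On each $M_i$ the function $\sigma$ is locally bounded away from zero. Along any convergent sequence of time slices it has two properties.
\begin{enumerate}[(a)]
\item If $y_i$ converges to the center of an isometrically embedded Euclidean disc of radius $\rho$, then $\liminf\sigma(y_i)\geq\rho$.
\item If the limit is a half-plane and $y_i$ converges to a boundary point, then $\sigma(y_i)\To0$.
\end{enumerate}
Property (a) is clear. For (b), note that the angle conditions are preserved when the four points are moved toward $y$ along segments, and that four such directions do not fit into a semicircle.

For $h\in[-\frac12,\frac12]$ consider the slice $S_{i,h}=\set{u_i=h}\cap\overline{B(e_i,1)}$. By the intermediate value theorem it contains points close to $(h,0)$. So by (b), $\inf_{S_{i,h}}\sigma\To0$ uniformly in $h$. Choose $y_{i,h}\in S_{i,h}$ with
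\[
\sigma_{i,h}:=\sigma(y_{i,h})\leq2\inf_{S_{i,h}}\sigma .
\]
By (a), $y_{i,h}$ is close to $(h,0)$. In particular $y_{i,h}\in B(e_i,3/4)$ for large $i$.

\begin{claim}
There is $L<\infty$ such that, for all large $i$ and all $h$,
\[
\int_{B(y_{i,h},L\sigma_{i,h})}R\geq\frac{\sigma_{i,h}}{L}.
\]
\end{claim}
Otherwise the inequality fails along a subsequence, with $h=h_i$ and $L=L_i\To\infty$. Rescale so that $\sigma_{i,h}=1$ and take a limit based at $y_{i,h}$. By Lemma \ref{lem:tripod} it is $\Real\times N'$ with $N'$ non-compact. By the same lemma and the intermediate value theorem, every point of $\set{0}\times N'$ is a limit of points of $S_{i,h}$, and $\sigma\geq\frac12$ at those points. Hence $N'$ is not a half-line, by (b). Since $\sigma=1$ at the base points, $N'$ contains no line, by (a). Therefore $N'$ is two-dimensional and the convergence is smooth. An orientable non-compact complete flat surface contains a line. So $N'$ is not flat, and $R$ has positive integral over some ball of the limit. This contradicts $L_i\To\infty$ and proves the claim.

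The intervals $(h-L\sigma_{i,h},h+L\sigma_{i,h})$ cover $[-\frac12,\frac12]$. By Vitali's lemma there is a finite disjoint subfamily of total length at least $\frac13$. The corresponding balls $B(y_{i,h},L\sigma_{i,h})$ are disjoint, because $u_i$ is $1$-Lipschitz, and they lie in $B(e_i,1)$ for large $i$. Summing over them gives $\int_{B(e_i,1)}R\geq1/(6L^2)$.
\end{proof}

On the other hand, a thin region has little volume to lose.

\begin{lemma}\label{lem:volume}
Let $I$ be a compact time interval of length at most $s^2$, and suppose that $r(x,t)\geq c_0s$ and $\lambda(x,t)\leq\lambda$ for $t\in I$. Then for all $K\geq1$,
\[
\sup_{t\in I}\vol B_t(x,2Ks)\leq CK^3\lambda s^2,\qquad \int_I\int_{B_t(x,Ks)}R\leq CK^3\lambda s^2 .
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eqn:CGT} and the Bishop--Gromov inequality. Let $\chi$ be a smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\phi=\chi(d_t(x,\cdot)/Ks)$. By \eqref{eqn:heatd} we have $(\pd_t-\Delta)\phi\leq Cs^{-2}$, and so
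\[
\frac{d}{dt}\int_M\phi=\int_M(\pd_t-\Delta)\phi-\int_MR\phi\leq Cs^{-2}\vol B_t(x,2Ks)-\int_MR\phi .
\]
Integration over $I$ gives the second inequality.
\end{proof}

We can now set up the iteration. Fix $\eta\in(0,1]$. Let $\eps=\eps(\eta)$ and $K_0=K_0(\eps)$, and fix any $K\geq K_0$. Let $A$ be a large constant. Suppose that
\begin{equation}\label{eqn:start}
x\text{ is $\eps$-planar at scale $s_0$ at time $0$},\qquad\lambda_0:=\lambda(x,0)\leq s_0/A^2 ,
\end{equation}
and put $s_j=2^js_0$. We call a sequence of times $0=t_0\geq t_1\geq\dots\geq t_k$ \emph{admissible} if $x$ is $\eps$-planar at scale $s_j$ at time $t_j$ for $j\leq k$, and
\[
t_{j+1}\in I_j:=[t_j-A\lambda_0s_j,\,t_j]\quad\text{for } j<k.
\]
Note that then
\begin{equation}\label{eqn:times}
\abs{t_k}\leq A\lambda_0s_k\leq s_k^2/A .
\end{equation}

\begin{proposition}\label{prop:iteration}
If $A$ is sufficiently large, depending only on $\eta$ and $K$, then every admissible sequence $t_0,\dots,t_k$ has the following properties.
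\begin{enumerate}
\item $r(x,t)\geq c_0s_j$ for $t\in I_j$, $j\leq k$. On the interval $J=I_0\cup\dots\cup I_k$ we have
\[
\lambda_0\leq\lambda(x,t)\leq(1+\eta)\lambda_0,\qquad\int_J\frac{dt}{r(x,t)}\leq\frac{s_k}{c_0A}.
\]
\item There is a time $t_{k+1}\in I_k$ at which $\int_{B(x,Ks_k)}R\leq s_k/K$.
\item If $x$ has a $K_0$-tripod at scale $s_k$ at this time, then $t_0,\dots,t_{k+1}$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
The length of $I_j$ is $A\lambda_0s_j\leq s_j^2/A\leq c_0s_j^2$. So Corollary \ref{cor:planar} and Lemma \ref{lem:scale} give $r(x,t)\geq c_0s_j$ on $I_j$. We have
\[
\sum_{j\leq k}\frac{A\lambda_0s_j}{(c_0s_j)^2}\leq\frac{2A\lambda_0}{c_0^2s_0}\leq\frac{2}{c_0^2A},\qquad
\sum_{j\leq k}\frac{A\lambda_0s_j}{c_0s_j}\leq\frac{(k+1)s_0}{c_0A}\leq\frac{s_k}{c_0A}.
\]
The first sum and Lemma \ref{lem:loop} give the bound for $\lambda$, and the second sum bounds the integral. This proves (1).

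By Lemma \ref{lem:volume} with $\lambda=2\lambda_0$, the mean value over $I_k$ of $\int_{B_t(x,Ks_k)}R$ is at most $CK^3s_k/A$. This proves (2). The same lemma gives $\vol B_t(x,s_k)\leq Cs_k^3/A^2$ for $t\in I_k$, so (3) follows from Lemma \ref{lem:edge}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

In this section, except in the final proof, $(M^3,g(t))$ is a complete non-compact ancient solution such that $g=g(0)$ has positive sectional curvature. Then $M$ is diffeomorphic to $\Real^3$, so Section 3 applies. Quantities without a time refer to $g$, and constants may depend on the flow. Our goal is a positive lower bound for
\[
v(y)=\vol B(y,1).
\]

By \cite[Theorem 1(a)]{GW} there is a smooth, Lipschitz, strictly convex exhaustion function $b$ on $M$. We normalize it so that its minimum is $b(o)=0$. For $a\geq1$ the level set $\Sigma_a=\set{b=a}$ is a $2$-sphere. We denote by $D_a$ its diameter as a subset of $M$. Convexity gives
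\[
c_1\leq\abs{\nabla b}\leq C_1\quad\text{on }\set{b\geq1},\qquad D_a\leq Ca .
\]

\begin{lemma}\label{lem:thick}
There is $v_0>0$ such that every $\Sigma_a$, $a\geq1$, contains a point with $v\geq v_0$.
\end{lemma}

\begin{proof}
The flow of $-\nabla b/\abs{\nabla b}^2$ defines a projection $\pi:\set{b\geq1}\To\Sigma_1$. This flow does not increase the distance between two points on the same level set. Indeed, $b$ is convex along a segment joining them and has equal values at its ends, so both terms in the first variation formula are non-positive. Two points at distance $d$ can be brought to the same level by moving one of them down by a length at most $C_1d/c_1$. Hence
\[
(\pi,b-a):Y_a=b^{-1}([a,a+1])\To\Sigma_1\times[0,1]
\]
is a homeomorphism whose Lipschitz constant, for the distance of $M$, is independent of $a$. So the Urysohn $2$-width of $Y_a$ exceeds a number $\rho\in(0,1)$ independent of $a$. Theorem \ref{thm:width} gives a point $z\in Y_a$ with $\vol B(z,\rho)\geq c\rho^3$. Since $z$ is within distance $1/c_1$ of $\Sigma_a$, the lemma follows from the Bishop--Gromov inequality.
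\end{proof}

\begin{lemma}\label{lem:limit}
Suppose $y_i\in\Sigma_{a_i}$, $s_i\geq1$ and $D_{a_i}/s_i\To\infty$. Then every limit of $(M,s_i^{-2}g,y_i)$ is a product $\Real\times N$ with $N$ non-compact.
\end{lemma}

\begin{proof}
We have $a_i/s_i\To\infty$, and hence $d(o,y_i)/s_i\To\infty$. The blow-down of $M$ is a metric cone. So there are points $q_i$ with $d(y_i,q_i)/d(o,y_i)\To1$ and $\cang oy_iq_i\To\pi$, and the limit splits as $\Real\times N$.

The functions $(b-a_i)/s_i$ subconverge to a convex $C_1$-Lipschitz function $\beta$. By following gradient lines of $b$, we see that every closed ball $\overline{B(p,\rho)}$ in the limit contains a point where $\beta\leq\beta(p)-c_1\rho$. In particular, $\beta$ has no local minimum. The base point is a zero of $\beta$. Since $\Sigma_{a_i}$ is connected, for every $\ell$ there is another zero at distance $\ell$ from it.

Suppose that $\delta=\diam N$ is finite, and take $\ell>2\delta$. The two zeros lie on the two ends of a slab $[h_1,h_2]\times N$ with $h_2-h_1\geq\ell/2$. The minimum of $\beta$ on the slab is attained on one of the ends, so $\beta\geq-C_1\delta$ on the slab. At a midpoint of the two zeros we have $\beta\leq0$, and the closed ball of radius $\ell/4$ around it lies in the slab. Hence $c_1\ell/4\leq C_1\delta$, which is false for large $\ell$.
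\end{proof}

For the rest of this section we take $\eta=1$, $\eps=\eps(1)$ and $K=K_0(\eps)$.

\begin{lemma}\label{lem:frame}
There are positive constants $\delta,\rho_0,c_2,D_*$ such that the following hold whenever $y\in\Sigma_a$, $D_a\geq D_*$ and $v(y)\leq\delta$.
\begin{enumerate}
\item Some point $x\in B(y,\rho_0)$ is $\eps$-planar at scale $1$.
\item There is a $2K$-tripod at $y$ at scale $c_2D_a$ whose three points have $r\geq c_2D_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\rho_0$ so that a half-plane, based at a point at distance at least $\rho_0-1$ from its boundary, is $\eps/2$-close to $\Real^2$. Consider any sequence $y_i\in\Sigma_{a_i}$ with $v(y_i)\To0$ and $D_{a_i}\geq i^2$. It is enough to show that (1) holds, and that (2) holds with $c_2=1/i$, for large $i$ in a subsequence.

Let $s_i=1$ or $s_i=D_{a_i}/\sqrt i$. In both cases $s_i^{-3}\vol B(y_i,s_i)\leq v(y_i)\To0$. So by Lemma \ref{lem:limit}, $(M,s_i^{-2}g,y_i)$ subconverges to a plane or a half-plane. The choice $s_i=1$ gives (1). For the second choice, take a $3K$-tripod at scale $1$ in the limit whose three points are interior points. Nearby points of $M$ form a $2K$-tripod at $y_i$ at scale $s_i$. By Lemma \ref{lem:plane}(1) they have $r\geq cs_i$, with $c$ independent of $i$. This gives (2).
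\end{proof}

\begin{proposition}\label{prop:compare}
After decreasing $\delta$ and increasing $D_*$, there are $c_3>0$ and $C_2>1$ with the following property. If $y,y'\in\Sigma_a$, where $D_a\geq D_*$, and if
\[
d(y,y')\leq c_3D_a,\qquad v(y)\leq\delta,\qquad v(y')\leq\delta,
\]
then $v(y')\leq C_2v(y)$.
\end{proposition}

\begin{proof}
Let $x$ and $x'$ be the points given by Lemma \ref{lem:frame}(1) for $y$ and $y'$. By Corollary \ref{cor:planar} and the Bishop--Gromov inequality, the ratios $\lambda(x,0)/v(y)$ and $\lambda(x',0)/v(y')$ are bounded above and below by positive constants. So it suffices to compare $\lambda(x,0)$ and $\lambda(x',0)$.

Fix a large $A$ as in Proposition \ref{prop:iteration}. If $\delta$ is small, both $x$ and $x'$ satisfy \eqref{eqn:start} with $s_0=1$. Let $\kappa>0$ be a small constant, depending only on $K$, and let $S=2^m$ satisfy
\[
\kappa c_2D_a/2<S\leq\kappa c_2D_a .
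\]
If $c_3$ is small and $D_*$ is large, then $m\geq1$ and the mutual distances of $x,x',y$ at time $0$ are at most $S/2$.

We claim that $x$ has an admissible sequence $t_0,\dots,t_m$. Suppose that $t_0,\dots,t_k$ is admissible, $k<m$, and let $t_{k+1}$ be given by Proposition \ref{prop:iteration}(2). Then
\[
\abs{t_{k+1}}\leq S^2,\qquad\int_{t_{k+1}}^0r(x,t)^{-1}dt\leq S .
\]
Let $q^\pm,z$ be the tripod at $y$ from Lemma \ref{lem:frame}(2). By Lemma \ref{lem:scale}, these three points have $r\geq c_0S/\kappa\geq S$ throughout $[-S^2,0]$. By \eqref{eqn:distortion}, the mutual distances of $x,q^\pm,z$ at time $t_{k+1}$ differ from those of $y,q^\pm,z$ at time $0$ by at most $CS$, where $C$ is universal. The distances from $y$ to $q^\pm$ and $z$ are at least $2KS/\kappa$. So for small $\kappa$, stability shows that $q^\pm,z$ form a $K$-tripod at $x$ at scale $s_k$ at time $t_{k+1}$. The claim now follows from Proposition \ref{prop:iteration}(3) by induction.

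In the same way $x'$ has an admissible sequence $t_0',\dots,t_m'$. The rest of the argument is symmetric in $x$ and $x'$, so we may assume $t_m\leq t_m'$. By \eqref{eqn:times} we have $\abs{t_m}\leq S^2/A$. Hence Lemma \ref{lem:scale} gives $r(x',t)\geq c_0S$ on $[t_m,t_m']$. Together with Proposition \ref{prop:iteration}(1), Lemma \ref{lem:loop} and \eqref{eqn:distortion}, this yields
\[
\lambda(x',0)\leq\lambda(x',t_m)\leq4\lambda(x',0),\qquad d_{t_m}(x,x')\leq\frac S2+\frac{CS}{A}<S,
\]
provided $A$ was chosen large enough. At time $t_m$ the point $x$ is $\eps$-planar at scale $S$. So by Corollary \ref{cor:planar}, $\lambda(x,t_m)$ and $\lambda(x',t_m)$ agree up to a factor $2$. Since $\lambda(x,0)\leq\lambda(x,t_m)\leq2\lambda(x,0)$, the numbers $\lambda(x,0)$ and $\lambda(x',0)$ agree up to a factor $8$.
\end{proof}

\begin{proposition}\label{prop:noncollapse}
We have $\inf_Mv>0$.
\end{proposition}

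\begin{proof}
It suffices to bound $v$ from below on $\Sigma_a$, uniformly in $a\geq1$. If $D_a\leq D_*$, this follows from Lemma \ref{lem:thick} and the Bishop--Gromov inequality.

Suppose $D_a>D_*$. We may assume that $\delta\leq v_0$, and that $v_{\min}=\min_{\Sigma_a}v$ is less than $\delta$. Since $\Sigma_a$ is connected, Lemma \ref{lem:thick} shows that $v$ takes every value in $[v_{\min},\delta]$ on $\Sigma_a$. Cover $\Sigma_a$ by $n_0$ balls of radius $c_3D_a/2$. By the Bishop--Gromov inequality, $n_0$ can be chosen to depend only on $c_3$. By Proposition \ref{prop:compare}, the values of $\log v$ that are at most $\log\delta$ and are taken on the part of $\Sigma_a$ in one ball lie in an interval of length $\log C_2$. Hence $v_{\min}\geq\delta\,C_2^{-n_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(M^3,g(t))$ be any complete ancient solution. We may assume that $M$ is non-compact for the first part of the argument, and we may pass to the universal cover. Fix $t_0\leq0$. By the strong maximum principle \cite{H4}, which is a local statement, $g(t_0)$ is flat, or is the product of a line and a positively curved surface, or has positive sectional curvature. In each case the volume of unit balls of $g(t_0)$ is bounded away from zero. This is clear in the first case. In the second it follows from the theorem of Croke and Karcher \cite{CK} that unit balls in a complete surface of non-negative curvature have area bounded away from zero. In the third it is Proposition \ref{prop:noncollapse}, or is trivial if the manifold is compact.

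By Lemma \ref{lem:scale} the curvature is bounded on $M\times[t_0-\delta,t_0]$ for some $\delta>0$. If $t_0<0$, Theorem \ref{thm:Chen} bounds it also for a short time after $t_0$. So the curvature is bounded on compact time intervals, as it trivially is when $M$ is compact. Hamilton's Harnack inequality \cite{Harnack} now applies and gives $\pd_tR\geq0$. Thus $R\leq\sup_MR(\cdot,0)<\infty$ on $M\times(-\infty,0]$.
\end{proof}

\section{Proof of Theorem \ref{thm:breather}}

Let $(M^3,g(t))$ be a complete nonflat steady breather. The rule $g(t+T)=\varphi^*g(t)$ extends it to a smooth complete Ricci flow for all $t\in\Real$. By Theorem \ref{thm:main} its curvature is bounded, and the Harnack inequality gives
\begin{equation}\label{eqn:Harnack}
\pd_tR\geq0,\qquad R(y',t-1)\leq R(y,t)\exp\left(\tfrac12d_{t-1}(y,y')^2\right).
\end{equation}
The function $\sup_MR(\cdot,t)$ is periodic and non-decreasing, hence constant. We rescale so that it equals $1$. Then $r\geq1$ everywhere. Since both $R$ and the metric are monotone in time, $r(y,t)$ is non-increasing in $t$.

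We use two known results. First, a complete nonflat Ricci flow on a simply connected surface that exists for all time and has bounded curvature is a cigar \cite{DS,Chu}. If the maximum of its scalar curvature is $R_0$, it is asymptotic to a cylinder of circumference $4\pi/\sqrt{R_0}$. Second, a complete simply connected Ricci flow that exists for all time, has bounded positive curvature operator, and whose scalar curvature attains its space-time supremum, is a gradient steady soliton \cite{Heternal}.

Suppose that $g(0)$ does not have positive sectional curvature. By the strong maximum principle, periodicity and uniqueness \cite{CZ}, the flow on the universal cover splits off a line. So it is $\Real\times\cigar$. The potential function of the cigar is invariant under all isometries of $\Real\times\cigar$, so it descends to $M$ and the theorem holds.

From now on $g(0)$ has positive sectional curvature. Then $M$ is non-compact, since the flow exists for all time, and Section 4 applies. By Hamilton's theorem it remains to prove

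\begin{proposition}\label{prop:max}
The function $R(\cdot,0)$ attains the value $1$.
\end{proposition}

We argue by contradiction, and assume for the rest of this section that $R(\cdot,0)<1$. We write $d=d_0$. The breather condition gives
\[
R(\varphi(y),0)=R(y,T)\geq R(y,0),\qquad d(\varphi(y),\varphi(y'))=d_T(y,y')<d(y,y')\quad(y\neq y').
\]

\begin{lemma}\label{lem:orbits}
For every $p\in M$, the points $\varphi^k(p)$ tend to infinity as $k\To\pm\infty$.
\end{lemma}

\begin{proof}
Suppose $\varphi^{k_j}(p)\To p_\infty$ with $k_j\To+\infty$, and let $y\in M$. The distances $d(\varphi^k(y),\varphi^k(p))$ decrease to a limit, and we may assume $\varphi^{k_j}(y)\To y_\infty$. Both $d(y_\infty,p_\infty)$ and $d(\varphi(y_\infty),\varphi(p_\infty))$ equal this limit, so $y_\infty=p_\infty$. Hence $R(y,0)\leq R(p_\infty,0)<1$ for all $y$, a contradiction. If $\varphi^{-k_j}(p)\To q$ with $k_j\To+\infty$, then $\varphi^{k_j}(q)\To p$, which we have just excluded.
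\end{proof}

The following lemma provides the tripods that let the iteration of Section 3 run forever.

\begin{lemma}\label{lem:auto}
For every $K_0\geq1$ there is $K\geq K_0$ with the following property. If $s\geq K$ and $\int_{B_t(p,Ks)}R\leq s/K$ for some $p$ and $t$, then $p$ has a $K_0$-tripod at scale $s$ at time $t$.
\end{lemma}

\begin{proof}
By periodicity we may assume $t\in[0,T]$. The metrics $g(t)$ in this range are uniformly equivalent, and $\abs{d_t-d}\leq C$ by \eqref{eqn:distortion}. Fix $y_0$ with $R(y_0,0)\geq\frac12$, and let $\mathcal O=\set{\varphi^k(y_0):k\geq0}$. This sequence tends to infinity, its consecutive points are at distance at most $\ell_0=d(y_0,\varphi(y_0))$, and $R(\cdot,t)\geq\frac12$ on it. By Proposition \ref{prop:noncollapse} and Shi's estimates, the integral of $R(\cdot,t)$ over a unit ball centered on $\mathcal O$ is at least some $c>0$. Hence for all large $\rho$,
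\begin{equation}\label{eqn:orbit}
d_t(p,\mathcal O)\leq\rho\quad\Longrightarrow\quad\int_{B_t(p,2\rho)}R\geq c\rho .
\end{equation}

Suppose that the lemma fails for $K=i$, with data $p_i,t_i,s_i$. By \eqref{eqn:orbit}, $d(p_i,\mathcal O)\geq is_i/2$ for large $i$. So $a_i=b(p_i)\To\infty$. Since $\mathcal O$ passes within distance $\ell_0$ of $\Sigma_{a_i}$, we get $D_{a_i}/s_i\To\infty$. By Lemma \ref{lem:limit}, and because $s_i\To\infty$, the spaces $(M,s_i^{-2}g(t_i),p_i)$ subconverge to $\Real\times N$ with $N$ non-compact. This space has a $2K_0$-tripod at scale $1$ at the base point, a contradiction.
\end{proof}

Let $p_i\To\infty$ in $M$. By Proposition \ref{prop:noncollapse} and Hamilton's compactness theorem, the flows $(M,g(t),p_i)$ subconverge smoothly to a flow that exists for all time. As in Lemma \ref{lem:limit}, each time slice of the limit contains a line. So if the limit is not flat, it is the product of a line and a cigar.

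\begin{lemma}\label{lem:girth}
For every $\eta\in(0,1]$ there are $r_1,c_4>0$ such that the following hold.
\begin{enumerate}
\item If $r(y,0)\geq r_1$, then $\lambda(y,0)\leq4\pi(1+\eta)^3$.
\item If $r(\cdot,t_*)\geq r_1$ on a compact set, for some $t_*\leq 0$, then $r(\cdot,t)\geq c_4\abs{t}$ on this set for all sufficiently negative $t$.
\end{enumerate}
Moreover there is a point $x$ with $\lambda(x,t)\leq 16\pi<r(x,t)$ for all $t\leq0$.
\end{lemma}

\begin{proof}
Let $\eps=\eps(\eta)$ and $K_0=K_0(\eps)$. Let $K$ be given by Lemma \ref{lem:auto} and $A$ by Proposition \ref{prop:iteration}. Take points $p_i$ with $R(p_i,0)\To1$. They tend to infinity, and the limit along them is $\Real\times\cigar$ with maximal scalar curvature $1$. Far from its axis this space is close to the product of $\Real^2$ and a circle of length $4\pi$. So we can find $s_0\geq K+16\pi/c_0+1$ and a point $x\in M$ that satisfy \eqref{eqn:start}, with $\lambda_0\leq4\pi(1+\eta)$.

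By Proposition \ref{prop:iteration} and Lemma \ref{lem:auto}, $x$ has an infinite admissible sequence $t_k$. We have $t_k\To-\infty$, because $r(x,t_k)\geq s_k\To\infty$ and $R(x,\cdot)$ is positive and continuous. For $t\in[t_{k+1},t_k]$ we have $r(x,t)\geq c_0s_k$ and $\abs t\leq2A\lambda_0s_k$. Hence, for all $t\leq0$,
\[
r(x,t)\geq2c_4\abs t,\qquad\lambda(x,t)\leq4\pi(1+\eta)^2,\qquad\text{where } c_4=\frac{c_0}{4A\lambda_0}.
\]
Together with $r(x,t)\geq c_0s_0$, this proves the last statement.

Suppose $r(y,t_*)\geq r_1$. Then $r(y,t)\geq r_1$ for all $t\leq t_*$, and \eqref{eqn:distortion} gives
\[
d_t(x,y)\leq d_{t_*}(x,y)+\frac{C\abs t}{r_1}+O(\log\abs t)\quad\text{as } t\To-\infty .
\]
Choose $r_1>32\pi$ with $C/r_1\leq c_4/2$. Then $d_t(x,y)\leq c_4\abs t$ for all sufficiently negative $t$, uniformly for $y$ in a compact set. Since $r$ is $1$-Lipschitz, this proves (2). For large $k$ it also gives $d_{t_k}(x,y)<s_k$, by \eqref{eqn:times}. So Corollary \ref{cor:planar} yields $\lambda(y,t_k)\leq4\pi(1+\eta)^3$. When $t_*=0$, Lemma \ref{lem:loop} carries this bound forward to time $0$, which proves (1).
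\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
We first show that there is a point $y$ for which
\[
R_\infty:=\lim_{t\To-\infty}R(y,t)>0 .
\]
Suppose not. By \eqref{eqn:Harnack}, $r(y,t)\To\infty$ as $t\To-\infty$ for every $y$. So every point has a compact neighborhood to which Lemma \ref{lem:girth}(2), with $\eta=1$, applies. Lemma \ref{lem:scale} then gives $\abs{\nabla^m\Rm}\leq C_m\abs t^{-m-2}$ on compact sets, for very negative $t$. Hence $g(t)$ converges smoothly to a flat metric $g_{-\infty}$ on $M$ as $t\To-\infty$. This metric is complete, because $g_{-\infty}\geq g(0)$. Since $M$ is diffeomorphic to $\Real^3$, it is Euclidean. But the point $x$ of Lemma \ref{lem:girth} has a geodesic loop of length at most $16\pi$ for every $g(t)$, $t\leq0$. This is impossible for metrics converging smoothly to the Euclidean metric.

Now let $y$ be such a point. Then $0<R_\infty\leq R(y,0)<1$. The points $p_k=\varphi^{-k}(y)$ tend to infinity by Lemma \ref{lem:orbits}, and
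\[
R(p_k,t)=R(y,t-kT)\To R_\infty\quad\text{for every } t .
\]
So a limit along $p_k$ is the product of a line and a cigar, and its scalar curvature at the base point equals $R_\infty$ at all times. At any fixed point of a cigar flow, the scalar curvature tends to its maximal value as $t\To+\infty$. Hence this cigar has maximal scalar curvature $R_\infty$, and its circumference at infinity is $4\pi/\sqrt{R_\infty}$. Going far from the axis of the limit, we find points of $M$ at which $r(\cdot,0)$ is arbitrarily large and $\lambda(\cdot,0)$ is arbitrarily close to $4\pi/\sqrt{R_\infty}$. By Lemma \ref{lem:girth}(1),
\[
R_\infty^{-1/2}\leq(1+\eta)^3\quad\text{for every }\eta\in(0,1].
\]
This contradicts $R_\infty<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:breather}]
The flat case is trivial. In all other cases we have shown that $g(t)$ is the flow of a gradient steady soliton. Finally, the flow of a steady soliton \eqref{eqn:soliton} is a complete steady breather. So $\Ric=\nabla^2f$ for some function $f$, and then $\mathscr L_{X-\nabla f}\,g=0$.
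\end{proof}

\end{document}
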